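\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\law}{\mathrm{law}}

\title{A note on locally Ramsey graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct $n$-vertex graphs in which every set of $\exp(O((\log\log n)^2))$ vertices contains both a clique and an independent set of size $\log n$. The best previous construction, due to Alon, Buci\'c and Sudakov, requires sets of size $\exp\exp((\log\log n)^{1/2+o(1)})$. Our graphs are random samples from an explicit graph in which very few sets lack a large clique or a large independent set.

The exponent $2$ cannot be reduced, and we include a proof of this. The threshold in this problem of Erd\H{o}s and Hajnal is therefore $\exp((\log\log n)^{2+o(1)})$.
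\end{abstract}

\section{Introduction}

A graph is {\em $(m,k)$-locally Ramsey} if every set of $m$ vertices contains both a clique and an independent set of size $k$. Let $m(n,k)$ be the minimum $m$ for which there is such a graph on $n$ vertices, and write $m(n)=m(n,\lceil\log n\rceil)$. Logarithms are natural unless a base is shown. Estimating $m(n,2)$ is the diagonal Ramsey problem. Erd\H{o}s and Hajnal~\cite{E} asked for the growth of $m(n,k)$ when $k$ grows with $n$. They singled out $k=\log n$, for which they conjectured $m(n)>\log^3 n$. Random graphs are poor here, since in them one needs $n^{\Omega(1)}$ vertices to guarantee a clique of size $\log n$. The best published bounds are
\begin{equation}\label{old}
\Omega\Bigl(\frac{\log^3 n}{\log\log n}\Bigr)\le m(n)\le \exp\exp\bigl((\log\log n)^{1/2+o(1)}\bigr).
\end{equation}
The lower bound is due to Alon and Sudakov~\cite{AS}. The upper bound is due to Alon, Buci\'c and Sudakov~\cite{ABS}, who alternated lexicographic products with random changes of edges. More generally, they showed $\log\log m(n,k)=O(\sqrt{\log\log n\cdot\log\log k})$ for $k\ge\log n$.

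\medskip

We take a different approach, following Mubayi and Verstra\"ete~\cite{MV}. They bound off-diagonal Ramsey numbers by starting from a structured graph which may have large independent sets. They show by the method of Alon and R\"odl~\cite{AR} that it has few independent sets of the relevant size, and then pass to a random set of vertices. We define a graph from the branches of a binary tree, count its sets with no clique or no independent set of size $k$, and sample in the same way. This gives our main result:

\begin{thm}\label{main}
There is a constant $C$ such that for all $k\ge2$ and $n\le e^k$,
\[
m(n,k)\le \exp(C\log^2 k).
\]
\end{thm}

Thus $\log\log m(n,k)\le 2\log\log k+O(1)$ throughout the range $k\ge\log n$. To show that the construction is close to optimal, we complement it with a lower bound.

\begin{thm}\label{main2}
There is a constant $c>0$ such that for all large $k$ and all $n\ge 2^{k/2}$,
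\[
m(n,k)\ge \exp\Bigl(\frac{c\log^2 k}{\log\log k}\Bigr).
\]
\end{thm}

Taking $k=\lceil\log n\rceil$, we see that Theorem~\ref{main} gives the correct exponent in the problem of Erd\H{o}s and Hajnal.

\begin{cor}\label{cor}
As $n\to\infty$,
\[
m(n)=\exp\bigl((\log\log n)^{2+o(1)}\bigr).
\]
\end{cor}

All probability spaces below are finite. We write $\KL(\mu\|\nu)$ for relative entropy and use four standard facts~\cite{CT}. They are the chain rule, Pinsker's inequality $\|\mu-\nu\|_1^2\le2\KL(\mu\|\nu)$, the bound $\KL(\mu\|\nu)\le L$ when $\mu\le e^L\nu$, and superadditivity: when $\nu$ is a product measure, $\KL(\mu\|\nu)$ is at least the sum of the relative entropies of the marginals.

\section{Proof of Theorem \ref{main}}

Since $m(n,k)\le n+1$, we may assume that $k$ is large. Let $D=20k$ and $p=k^{-3}$, and take the complete binary tree with levels $0,1,\dots,D$. A {\em branch} is a path from the root to a leaf. Let $\Omega$ be the set of pairs $x=(z,F)$, where $z$ is a branch and $F$ is a set of nodes. Let $\lambda$ be the probability measure on $\Omega$ under which $z$ is uniform and each node lies in $F$ with probability $p$, all independently. For $U\subseteq\Omega$, let $\lambda_U$ denote $\lambda$ conditioned on $U$.

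Say that $(z,F)$ and $(z',F')$ {\em meet at level $i\ge1$} if the node of $z$ at level $i$ lies in $F'$ and the node of $z'$ at level $i$ lies in $F$. Color the pair red if the last level at which they meet is odd, and blue otherwise. Pairs which never meet are blue, and the rule also applies to pairs of equal points.

\begin{lem}\label{pair}
Let $\lambda(U)\ge e^{-10k}$ and fix a color. There are $A,A'\subseteq U$, each of measure at least $2k^{-14}\lambda(U)$, such that for every $y\in A'$,
\[
\lambda_A\{x: xy\hbox{ does not have this color}\}\le\varepsilon:=60k^{-2}.
\]
\end{lem}

\begin{proof}
Consider the levels $i\ge1$ whose parity corresponds to the given color. For a node $a$ on one of them, let $U_a=\{(z,F)\in U:a\in z\}$. Call $a$ {\em heavy} if $\lambda_U(U_a)\ge k^{-10}$, and {\em light} otherwise. On the last of these levels all nodes are light, since $e^{10k}2^{1-D}<k^{-10}$. So every branch has a first light node, which is either on level $1$ or $2$ or a grandchild of a heavy node. If every level had fewer than $k^8$ heavy nodes, then $U$ would be covered by at most $4Dk^8<k^{10}$ sets $U_a$ with $a$ light, which is impossible. Hence some level $i$ contains a set $\mathcal P$ of $k^8$ heavy nodes.

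Fix $a\in\mathcal P$ and put $\mu=\lambda_{U_a}$, so that $\KL(\mu\|\lambda)\le11k$. The relative entropy of a Bernoulli law of mean $q'$ with respect to one of mean $q$ is at least $(q'-q)^2/(2\max\{q,q'\})$. This is at least $q/12$ when $|q'-q|\ge q/2$. By superadditivity, in any family of $\lambda$-independent events of probability $q$, all but at most $132k/q$ have $\mu$-probability between $q/2$ and $3q/2$.

For $b\in\mathcal P$, let $w_b$ be a proper descendant of $b$ maximizing $\mu(b,w_b\in F)$. We apply the last observation to the events $\{b\in F\}$, and then to the events $\{b,w_b\in F\}$. It shows that all but at most $264k^7$ nodes $b\in\mathcal P$ satisfy
\begin{equation}\label{fresh}
\mu(b\in F)\ge p/2\quad\hbox{and}\quad \mu(w\in F\mid b\in F)\le3p\ \hbox{ for all proper descendants $w$ of $b$.}
\end{equation}
As $528k^7<k^8$, there are $a,b\in\mathcal P$ such that (\ref{fresh}) holds both for $(a,b)$ and for $(b,a)$. Let
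\[
A=\{(z,F)\in U_a:b\in F\},\qquad A'=\{(z,F)\in U_b:a\in F\}.
\]
Both sets have measure at least $k^{-13}\lambda(U)/2$, and every $x\in A$ meets every $y\in A'$ at level $i$. For $x=(z,F)$ to meet a given $y\in A'$ later, $F$ must contain one of the at most $D$ nodes below $b$ on the branch of $y$. By (\ref{fresh}), this has $\lambda_A$-probability at most $3pD=\varepsilon$.
\end{proof}

From here on we treat red; the argument for blue is identical. We turn nearly monochromatic pairs into a nearly monochromatic set by repeated doubling, an idea going back to Erd\H{o}s and Hajnal~\cite{EH}. Put $h=\lceil\log_2(16k)\rceil$ and $\gamma=k^{-14h}/4$.

\begin{lem}\label{set}
If $\lambda(U)\ge e^{-5k}$, then there is $U^*\subseteq U$ with the following property. Given fewer than $k$ points of $U^*$, the set of points of $U^*$ joined in red to all of them has measure at least $\gamma\lambda(U)$.
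\end{lem}

\begin{proof}
The {\em blue density} of a probability measure is the probability that two independent samples form a blue pair. We claim that if $\lambda(U)\ge k^{14j}e^{-10k}$, then some probability measure $\nu\le k^{14j}\lambda_U$ has blue density at most $2^{-j}+2\varepsilon$.

This is trivial for $j=0$. For $j\ge1$, take $A,A'$ from Lemma~\ref{pair} and obtain a measure $\nu'$ on $A'$ by induction. By Markov's inequality, the points of $A$ whose blue neighborhood has $\nu'$-measure at most $2\varepsilon$ form a set $A''$ with $\lambda(A'')\ge\lambda(A)/2\ge k^{-14}\lambda(U)$. Obtain $\nu''$ on $A''$ by induction. Then $\nu=(\nu'+\nu'')/2$ satisfies $\nu\le k^{14j}\lambda_U$ and has blue density at most $\frac12(2^{1-j}+2\varepsilon)+\frac12\cdot2\varepsilon$. This proves the claim.

Take $j=h$, so that the blue density of $\nu$ is at most $1/(8k)$. Let $U^*$ consist of the points of $U$ whose blue neighborhood has $\nu$-measure at most $1/(4k)$. Then $\nu(U^*)\ge1/2$. Removing fewer than $k$ such neighborhoods leaves a set of $\nu$-measure at least $1/4$, and hence of $\lambda$-measure at least $\gamma\lambda(U)$.
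\end{proof}

We now count sets with no red clique in the manner of Kleitman and Winston~\cite{KW} and Alon and R\"odl~\cite{AR}. Put $g=\lceil5k/\gamma\rceil$, $f=kg$ and $m=f^2$, so that $\log m=O(\log^2k)$. In a sequence of points, a {\em red clique} is a set of indices whose points are pairwise red.

\begin{lem}\label{count}
The probability that $m$ independent samples $x_1,\dots,x_m$ from $\lambda$ contain no red clique of size $k$ is at most $e^{-2km}$.
\end{lem}

\begin{proof}
Fix a choice of $U^*$ for each $U$. Given a sequence with no red clique of size $k$, start with $U=\Omega$ and all indices unused. Repeat the following step while $\lambda(U)\ge e^{-5k}$. Among the unused indices whose points lie in $U^*$, choose a maximal red clique $I$, possibly empty, and declare its indices used. Then delete from $U$ all points of $U^*$ joined in red to every $x_i$ with $i\in I$.

By maximality of $I$, all points with unused indices stay in $U$. Since $|I|<k$, each step multiplies $\lambda(U)$ by at most $1-\gamma$, so there are at most $g$ steps. There are at most $(m+1)^f$ possible lists of sets $I$. The list and the points with used indices determine the final set $U$. This set has measure less than $e^{-5k}$ and contains the other points, of which there are at least $m-f$. The required probability is therefore at most $(m+1)^fe^{-5k(m-f)}\le e^{-2km}$.
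\end{proof}

{\bf Proof of Theorem \ref{main}.} Take independent samples $x_1,\dots,x_n$ from $\lambda$, and define a graph on $[n]$ by joining $i$ and $j$ when $x_ix_j$ is red. By Lemma~\ref{count} for both colors, the expected number of $m$-sets which lack a clique or an independent set of size $k$ is at most
\[
2n^me^{-2km}\le2e^{-km}<1.
\]
Some outcome is therefore $(m,k)$-locally Ramsey. \qed

\section{Proof of Theorem \ref{main2}}

Let $G$ be an $(m,k)$-locally Ramsey graph with vertex set $V$, where $|V|\ge2^{k/2}$. We may assume $k\le m\le\exp(\log^2k)$. Let $R$ be a power of two with $k^{1/70}/2<R\le k^{1/70}$, and note that $\log(64m)\le R$.

The cliques of $G$ will be used to find a random measure on $V$ which is nearly complete, and usually remains so on any set fixed in advance. Iterating this along a binary tree produces a large set with no large independent set.

For a nonnegative measure $\nu$ on $V$, let $\|\nu\|_\infty$ be its largest atom. Let $e(\nu)$ be the sum of $\nu(x)\nu(y)$ over all ordered nonadjacent pairs, including those with $x=y$. Put $b(\nu)=e(\nu)/\nu(V)$ and $b(0)=0$. Then $0\le b(\nu)\le\nu(V)$. The partial derivatives of $b$ lie in $[-1,2]$, so
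\begin{equation}\label{lip}
|b(\nu)-b(\nu')|\le2\|\nu-\nu'\|_1.
\end{equation}
For a random vertex $X$ and a random variable $Z$, put
\[
\beta(X\mid Z)=\sum_z b\bigl(\Prob(X=\cdot\,,Z=z)\bigr).
\]
This is the probability that two conditionally independent copies of $X$ given $Z$ are nonadjacent. By (\ref{lip}), changing the law of $(X,Z)$ by $\delta$ in $\ell^1$ changes $\beta(X\mid Z)$ by at most $2\delta$.

We need a form of the correlation rounding lemma; see Raghavendra and Tan~\cite{RT}.

\begin{lem}\label{pin}
Let $K$ divide $N$, and let $Y_1,\dots,Y_{2N}$ be exchangeable given $Z$. Suppose there are probability measures $Q_Z$ with $\E\,\KL(\law(Y_{\le2N}\mid Z)\|Q_Z^{\otimes2N})\le2NR$. Write $Z_t=(Z,Y_{\le t})$. Then for some $t\le N-K$,
\[
\E\bigl\|\law(Y_{t+1},\dots,Y_{t+K}\mid Z_t)-\law(Y_{t+1}\mid Z_t)^{\otimes K}\bigr\|_1\le2K\sqrt{R/N}.
\]
\end{lem}

\begin{proof}
Let $d_t=\E\,\KL(\law(Y_{t+1}\mid Z_t)\|Q_Z)\ge0$. By exchangeability, $d_t$ is a constant minus the conditional entropy of $Y_{2N}$ given $Z_t$, so it is nondecreasing. The chain rule gives $\sum_{t<2N}d_t\le2NR$, and hence $d_N\le2R$. So $d_{t+K}-d_t\le2RK/N$ for some $t\le N-K$. The expected relative entropy between the two displayed laws is $\sum_{j<K}(d_{t+j}-d_t)\le2RK^2/N$. Now apply Pinsker's inequality.
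\end{proof}

In the next lemma each vertex $x$ emits a random signal with law $W(\cdot|x)$. We seek a measure which is nearly complete after conditioning on the signal. The proof hides one signal among many, as in direct product arguments such as that of Raz~\cite{Raz}.

\begin{lem}\label{signal}
Let $\mu$ be a probability measure on $V$ with $\|\mu\|_\infty\le a\le\exp(-R^{67})$. Let $P_0$ and $W(\cdot|x)$, for $x$ in the support of $\mu$, be probability measures on a finite set with $W(s|x)\le e^RP_0(s)$. Then there is a probability measure $\mu'$ on the support of $\mu$ with $\|\mu'\|_\infty\le\frac12a\exp(R^{67})$ and
\[
\Phi(\mu'):=\sum_s b\bigl(W(s|\cdot)\mu'\bigr)\le11/R.
\]
\end{lem}

\begin{proof}
Set $T=2R^5$, $r=R^8$, $M=R^{21}$, $K=R^{23}$, $N=R^{65}$ and $a_1=aR^9e^{RN}$.

\smallskip
{\em Step 1: nearly independent signals.} Draw a vertex from $\mu$ and let it emit $2N$ independent signals. Lemma~\ref{pin}, with $Q=P_0$, gives $t_0\le N-K$ with error at most $2R^{-9}$. With probability at least $1-R^{-9}$, the observed sequence of the first $t_0+K$ signals is at least $R^{-9}$ times as likely as it is under $P_0^{\otimes(t_0+K)}$. In that case, by Bayes' rule, the conditional law of the vertex has atoms at most $a_1$. Fix values of the first $t_0$ signals for which the $\ell^1$ error and the conditional probability of a larger atom sum to at most $3R^{-9}$.

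Let $\nu$ and $P$ be the resulting laws of the vertex and of the next signal, and put $w(s,x)=W(s|x)/P(s)$ for $P(s)>0$. For $s=(s_1,\dots,s_K)$ and $J\subseteq[K]$ define
\[
\Delta_J(s)=\sum_x\nu(x)\prod_{c\notin J}w(s_c,x),\qquad
\nu_s(x)=\frac{\nu(x)}{\Delta_\emptyset(s)}\prod_{c\in[K]}w(s_c,x),
\]
the latter when $\Delta_\emptyset(s)>0$. Thus $\Delta_\emptyset$ is the density of the next $K$ signals with respect to $P^{\otimes K}$, and $\Delta_J$ is its average over the coordinates in $J$. Hence $\E|\Delta_J-1|\le3R^{-9}$ under $P^{\otimes K}$. Call $s$ {\em good} if
\begin{itemize}
\item $\Delta_\emptyset(s)\ge1/2$ and $\|\nu_s\|_\infty\le a_1$, and
\item for each of the sizes $r-1$ and $r$, at most an $R^{-8}$ fraction of the sets $J$ of that size have $\Delta_J(s)>2$.
\end{itemize}
By Markov's inequality, a sample from $P^{\otimes K}$ fails to be good with probability at most $9R^{-9}+6/R\le1/4$.

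\smallskip
{\em Step 2: choosing a clique.} Fix $2m$ words $u\in[M]^K$, any two of which agree in at most $2K/M$ places. Random words have this property with positive probability by the Chernoff bound, since $(2m)^2e^{-K/(3M)}<1$. Let $S=(S_{c,v})$ be an array of independent samples from $P$, with columns $S_c$ for $c\in[K]$ and rows $v\in[M]$. Put $S[u]=(S_{c,u(c)})_{c\in[K]}$. For each word $u$ with $S[u]$ good, independently draw a vertex from $\nu_{S[u]}$.

With probability at least $1/2$, at least $m$ vertices are drawn. Given $S$, they are distinct with probability at least $1-2m^2a_1\ge1/2$. From now on we condition on both events. Choose a clique of size $k$ among the drawn vertices by a fixed rule, and order it uniformly at random. Let $Y_i=(u_i,X_i)$ consist of the word and the vertex of its $i$th member. For $\ell\le T$ and any possible value $y=((u_i,x_i))_{i\le\ell}$,
\begin{equation}\label{dom}
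\Prob(S=s,\,Y_{\le\ell}=y)\le4P^{\otimes KM}(s)\prod_{i\le\ell}\nu_{s[u_i]}(x_i).
\end{equation}

{\em Step 3: hiding columns.} Let $J\subseteq[K]$ be an independent uniformly random set of a given size, either $r-1$ or $r$. Let $S^J$ consist of $J$ and the columns outside $J$. Let $\mathcal G(J,\ell)$ be the event that $u_1(c),\dots,u_\ell(c)$ are distinct for each $c\in J$ and that $\Delta_J(S[u_i])\le2$ for each $i\le\ell$. It fails with probability at most $T^2r/M+TR^{-8}\le R^{-2}$. So conditioning on it changes any value of $\beta$ by at most $4R^{-2}$.

Let $Q=Q_{S^J}$ be the following law of a pair $(u,x)$. The word $u$ is uniform among our $2m$ words, and $x$ has law proportional to $\nu(x)\prod_{c\notin J}w(S_{c,u(c)},x)$. Let $\Pi_{c,y}$ be the product law on column $c$ in which the entry in row $u_i(c)$ has law $W(\cdot|x_i)$ for $i\le\ell$, and the other entries have law $P$. Where these descriptions are undefined, choose the laws arbitrarily.

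On $\mathcal G(J,\ell)$ we have $\nu_{S[u_i]}(x_i)\le8m\,Q(u_i,x_i)\prod_{c\in J}w(S_{c,u_i(c)},x_i)$. Consider the experiment which draws $J$, then the columns outside $J$ with independent entries from $P$, then $y$ from $Q^{\otimes\ell}$, and finally the columns $c\in J$ independently from $\Pi_{c,y}$. By (\ref{dom}), the law of $(J,S,Y_{\le\ell})$ given $\mathcal G(J,\ell)$ is at most $8(8m)^\ell\le e^{TR}$ times the law of this experiment. By the chain rule and superadditivity, conditionally on $\mathcal G(J,\ell)$,
\begin{align}
\E\,\KL\bigl(\law(Y_{\le\ell}\mid S^J)\,\|\,Q^{\otimes\ell}\bigr)&\le TR,\label{kl1}\\
\E\sum_{c\in J}\KL\bigl(\law(S_c\mid S^J,Y_{\le\ell})\,\|\,\Pi_{c,Y_{\le\ell}}\bigr)&\le TR.\label{kl2}
\end{align}

{\em Step 4: a nearly complete measure.} Take such a random set $J'$ of size $r-1$. Given $\mathcal G(J',T)$ and $S^{J'}$, the variables $Y_1,\dots,Y_T$ are exchangeable. By (\ref{kl1}), Lemma~\ref{pin} applies with $2$ and $T/2$ in place of $K$ and $N$. It gives $t\le T-2$ with error at most $4R^{-2}$. Write $(u,X)=Y_{t+1}$ and $Z'=(S^{J'},Y_{\le t})$. Since $X_{t+1}$ and $X_{t+2}$ are always adjacent, $\beta(X\mid Z')\le4R^{-2}$ conditionally on $\mathcal G(J',T)$. Without this conditioning, $\beta(X\mid Z')\le8R^{-2}$.

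Choose $j$ uniformly from $[K]\setminus J'$, and take two conditionally independent copies of $(u,X)$ given $Z'$. Their words are equal with probability at most $1/(k-t)\le2/k$, since the clique was ordered at random. Distinct words agree at $j$ with probability at most $4/M$. So the probability $q$ that the two vertices are nonadjacent and the two words agree at $j$ is at most $32R^{-2}/M+2/k$.

Given $(Z',j)$, let $\rho_v$ be the probability that $u(j)=v$. Let $\beta_v$ be the probability that two copies of $X$, both conditioned on $u(j)=v$, are nonadjacent. Then $q=\E\sum_v\rho_v^2\beta_v$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{near}
\beta(X\mid Z',j,u(j))=\E\sum_{v\in[M]}\rho_v\beta_v\le\sqrt{Mq}\le6/R.
\end{equation}

{\em Step 5: replacing column $j$.} Put $J=J'\cup\{j\}$ and $Z=(S^J,Y_{\le t},j,u(j))$. The left side of (\ref{near}) is then $\beta(X\mid Z,S_j)$. Condition on $\mathcal G(J,t+1)$ for the rest of the proof, and let $\mu_Z=\law(X\mid Z)$. Given $J$, $S$ and the $Y_i$, the index $j$ is uniform in $J$. By (\ref{kl2}) and Pinsker's inequality, replacing $S_j$ by a new sample from $\Pi_{j,Y_{\le t+1}}$ changes the law of $(X,Z,S_j)$ by at most $\sqrt{2TR/r}=2/R$ in $\ell^1$.

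In the new column, the entry in row $u(j)$ has law $W(\cdot|X)$. The other entries are drawn independently from laws determined by $Z$. So after the replacement, $\beta(X\mid Z,S_j)$ equals $\E\,\Phi(\mu_Z)$. Therefore
\[
\E\,\Phi(\mu_Z)\le6/R+4R^{-2}+4/R.
\]

It remains to remove large atoms. Let $a_2=8R^2(2m)^Ta_1$ and $L_Z=\{x:\mu_Z(x)>a_2\}$. This set has at most $1/a_2$ elements, and is determined by $J$, $j$, $S$, $Y_{\le t}$ and $u$. We sum (\ref{dom}) with $\ell=t+1$, first over $x_{t+1}\in L_Z$, and allow a factor $2$ for the conditioning. This gives $\E\,\mu_Z(L_Z)\le8(2m)^Ta_1/a_2=R^{-2}$. So some value $z$ satisfies $\Phi(\mu_z)+4\mu_z(L_z)\le11/R$. Let $\mu'$ be $\mu_z$ conditioned on the complement of $L_z$. Then $\|\mu'-\mu_z\|_1=2\mu_z(L_z)$, so $\Phi(\mu')\le11/R$ by (\ref{lip}). Also $\|\mu'\|_\infty\le2a_2\le\frac12a\exp(R^{67})$.
\end{proof}

Put $\theta=\sqrt{11/R}$ and $\sigma=e^{-R}$. Duality now gives one random measure which works for every fixed set.

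\begin{lem}\label{dual}
Let $\mu$ be a probability measure on $V$ with $\|\mu\|_\infty\le a\le\frac12\exp(-R^{67})$. There is a random probability measure $\mu'$ with $\|\mu'\|_\infty\le a\exp(R^{67})$ such that for every $A\subseteq V$,
\[
\E\,\mu'(A)\le4\mu(A)\qquad\hbox{and}\qquad\E\,b(1_A\mu')\le4\theta^2\mu(A)+4\sigma.
\]
\end{lem}

\begin{proof}
Consider the compact set of probability measures $\mu'$ on the support of $\mu$ which satisfy the stated bound on atoms. On this set consider the continuous functions $\mu'(x)/\mu(x)$ for $\mu(x)>0$, and $b(1_A\mu')/(\theta^2\mu(A))$ for $\mu(A)\ge\sigma$. It suffices to find a random $\mu'$ under which each of these has mean at most $4$, since sets with $\mu(A)<\sigma$ are then covered by $b(1_A\mu')\le\mu'(A)$. By the minimax theorem, it is enough to show that every convex combination of the functions, with coefficients $\alpha_x$ and $\alpha_A$, is at most $4$ at some $\mu'$.

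The function $\phi(x)=\alpha_x/\mu(x)+\sum_A\alpha_A1_A(x)/\mu(A)$ has $\mu$-mean $1$, so $U=\{x:\phi(x)\le2\}$ has $\mu(U)\ge1/2$. Let $x\in U$ emit the signal $A$ with probability $\alpha_A1_A(x)/(2\mu(A))$, and a blank signal otherwise. Let $P_0(A)=\alpha_A/2$, with the remaining mass on the blank. Lemma~\ref{signal} applies to $\mu$ conditioned on $U$, with $2a$ in place of $a$. It gives $\mu'$ on $U$ with $\sum_A\alpha_Ab(1_A\mu')/(\theta^2\mu(A))\le2$. As $\phi\le2$ on $U$, we also have $\sum_x\alpha_x\mu'(x)/\mu(x)\le2$.
\end{proof}

For $\|\mu\|_\infty\le\exp(-(h+1)R^{67})$, define a random sequence $\mathcal T_h(\mu)$ of $2^h$ vertices as follows. If $h=0$, take one sample from $\mu$. Otherwise draw $\mu'$ from Lemma~\ref{dual}, and concatenate two independent copies of $\mathcal T_{h-1}(\mu')$. A set of positions is {\em independent} if its vertices are pairwise nonadjacent, repetitions being allowed.

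We measure sets of positions by their rank, as Ehrenfeucht and Haussler~\cite{EHa} do for decision trees. Every nonempty set has rank at least $0$. For $i\ge1$, a set has rank at least $i$ if $h\ge1$ and either its part in one half has rank at least $i$, or its parts in both halves have rank at least $i-1$. By induction on $h$, a set which does not have rank at least $i$ has at most $\sum_{j<i}\binom hj\le(h+1)^i$ elements.

\begin{lem}\label{rank}
For $A\subseteq V$, the probability that $\mathcal T_h(\mu)$ has an independent set of rank at least $i$ with all its vertices in $A$ is at most $16^h\theta^i\mu(A)+(16/\theta)^h\sigma$.
\end{lem}

\begin{proof}
The expected number of terms in $A$ is at most $8^h\mu(A)$, which settles $i=0$. The case $h=0$, $i\ge1$ is trivial. Let $h,i\ge1$ and use induction on $h$. Put $\kappa=16^{h-1}\theta^i$ and $\tau=(16/\theta)^{h-1}\sigma$, and condition on $\mu'$. The probability that a single half contains such a set is at most $2\kappa\mu'(A)+2\tau$.

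Now consider sets with rank at least $i-1$ in both halves. Let $B$ be the set of $y\in A$ for which the first half has an independent set of rank at least $i-1$ with vertices in $A\setminus N_G(y)$. By induction,
\[
\E\,\mu'(B)\le(\kappa/\theta)\,e(1_A\mu')+\tau\mu'(A).
\]
The second half is independent of $B$, and must have an independent set of rank at least $i-1$ with vertices in $B$. By induction again, this has probability at most
\[
(\kappa/\theta)^2e(1_A\mu')+(\kappa/\theta)\tau\mu'(A)+\tau.
\]
If $\kappa\mu'(A)\le1$, this is at most $\kappa\theta^{-2}b(1_A\mu')+2\tau/\theta$. Otherwise the probability is trivially at most $\kappa\mu'(A)$. The total conditional probability is thus at most
\[
3\kappa\mu'(A)+\kappa\theta^{-2}b(1_A\mu')+4\tau/\theta.
\]
By Lemma~\ref{dual}, its mean is at most $16\kappa\mu(A)+4\kappa\sigma/\theta^2+4\tau/\theta\le16\kappa\mu(A)+8\tau/\theta$, as required.
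\end{proof}

{\bf Proof of Theorem \ref{main2}.} Let
\[
h=\lceil\log_2(km)\rceil=O(\log^2k),\qquad i=\Bigl\lceil\frac{4h+2}{\log_2(1/\theta)}\Bigr\rceil=O\Bigl(\frac{\log m}{\log k}\Bigr).
\]
Since $(h+1)R^{67}=o(k)$, we may apply Lemma~\ref{rank} to the uniform measure on $V$, with $A=V$. Both terms in the bound are at most $1/4$. So some sequence of $2^h\ge km$ vertices has no independent set of more than $(h+1)^i$ positions.

Suppose $(h+1)^i<k$. Then each vertex occurs fewer than $k$ times, so the sequence contains $m$ distinct vertices spanning no independent set of size $k$. This is a contradiction. Hence
\[
\log k\le i\log(h+1)=O\Bigl(\frac{\log m\cdot\log\log k}{\log k}\Bigr),
\]
which proves the theorem. \qed

\section{Multicolor constructions}

The construction for Theorem~\ref{main} extends to any fixed number $q$ of colors. Color a pair of points of $\Omega$ by the residue modulo $q$ of the last level at which they meet, using $0$ if they never meet. In Lemma~\ref{pair}, use the levels in one residue class. There are now at most $2^qDk^8$ candidates for the first light node of a branch, which is still less than $k^{10}$ for large $k$. In Lemmas~\ref{set} and~\ref{count}, read ``blue'' as ``not red''. A union bound over the $q$ colors then gives the following.

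\begin{thm}
Let $q\ge2$, let $k$ be large in terms of $q$, and let $n\le e^k$. There is a $q$-coloring of the edges of $K_n$ in which every set of $\exp(O(\log^2k))$ vertices contains a monochromatic $K_k$ in each of the $q$ colors.
\end{thm}

\section{Concluding remarks}

$\bullet$ Corollary~\ref{cor} determines the exponent, but we have not determined the order of magnitude of $\log m(n)$. Our two bounds differ by a factor of order $\log\log\log n$. This factor enters in the last step of the proof of Theorem~\ref{main2}, where a bound on rank is converted to a bound on size. We conjecture that $\log m(n)=\Theta((\log\log n)^2)$.

\medskip

$\bullet$ Theorem~\ref{main} is nontrivial for $k$ up to $\exp(c'\sqrt{\log n})$, for some $c'>0$. We do not know whether it remains close to optimal when $k$ is larger than every power of $\log n$.

\medskip

$\bullet$ The coloring of $\Omega$ is explicit, and randomness is used only to choose the $n$ points. An explicit choice of these points would give explicit locally Ramsey graphs with the same parameters.

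\end{document}
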